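\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}
\title{Upper bounds for sphere packings in symmetric spaces of any rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that congruent balls pack a simply connected symmetric space of nonpositive curvature and dimension $n\geq 2$ with density at most $ne^{-n/16}$. The bound does not depend on the radius, the rank, or the scaling of the irreducible factors. Exponential decay of the density was known for Euclidean and real hyperbolic spaces. To our knowledge, this is the first such bound for noncompact type in higher rank. It covers $\mathrm{SL}_m(\R)/\mathrm{SO}(m)$, the Siegel upper half spaces, and products of hyperbolic planes. The two ingredients are an inequality for the mean square distance among positive definite matrices that is independent of their size, and a sharp lower bound for the Laplacian of a log-determinant.
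\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Sphere packings in symmetric spaces}
Let $X$ be a simply connected Riemannian symmetric space of nonpositive curvature and dimension $n$. Its \emph{rank} is the largest dimension of a flat in $X$. We write $d$ for the distance and $G$ for the identity component of the isometry group. We fix a base point $o$, and $B_r$ denotes the open ball of radius $r$ about $o$. An \emph{$r$-packing} is a set $\mathcal P\subset X$ whose distinct points are at distance at least $2r$, so that the open balls of radius $r$ centered at these points are disjoint.

When volume grows exponentially, the proportion of a large region covered by a packing is dominated by boundary effects. We therefore use the notion of density due to Bowen and Radin~\cite{BR}; see~\cite{W2} for general symmetric spaces. An \emph{invariant random $r$-packing} is a random $r$-packing $\mathcal P$ whose law is $G$-invariant. Its density $\dens(\mathcal P)$ is the probability that one of its balls contains $o$, and
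\[
\delta(X,r):=\sup_{\mathcal P}\dens(\mathcal P).
\]
For $X=\R^n$ this is the usual optimal density $\delta_n$. The measure $W\mapsto\mathbb E\,\#(\mathcal P\cap W)$ is locally finite and $G$-invariant, so it is a multiple of the volume. Evaluating it on $B_r$ determines the multiple:
\begin{equation}\label{intensity}
\mathbb E\,\#(\mathcal P\cap W)=\dens(\mathcal P)\,\frac{\vol(W)}{\vol(B_r)}
\qquad\text{for every Borel set }W\subset X.
\end{equation}

In Euclidean space, the density decays exponentially with the dimension. Blichfeldt~\cite{Bl} proved $\delta_n\leq\frac{n+2}{2}2^{-n/2}$, and Kabatiansky and Levenshtein~\cite{KL} proved $\delta_n\leq 2^{-(0.599+o(1))n}$. The linear programming bound of Cohn and Elkies~\cite{CE} was recently shown to have exponent $0.6044\ldots$~\cite{OAI}, and Zubrilina~\cite{Z} has improved on that exponent by a small constant.

In real hyperbolic space $\HH^n$, the density depends on the radius. B\"or\"oczky~\cite{Bo} gave a simplicial bound, and Cohn and Zhao~\cite[Section 4]{CZ} proved the uniform estimate
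\begin{equation}\label{CZbound}
\sup_{r>0}\delta(\HH^n,r)\leq 2^{-(0.599+o(1))n}.
\end{equation}
Their argument applies~\eqref{intensity} to a ball larger than $B_r$. By the law of cosines, the centers lying in this ball project to a spherical code, and this limits their number.

Much less is known in higher rank. Wackenhuth~\cite{W1,W2} extended the Cohn--Elkies inequality to irreducible symmetric spaces of noncompact type. A numerical bound from that inequality requires a test function, and he points out that in higher rank it is difficult even to write the positivity condition explicitly. We know of no test function giving exponential decay there.

The geometric argument also breaks down, since the distance between two points is no longer determined by two radii and an angle. Replacing the law of cosines by curvature comparison loses a factor that grows with the rank. For instance, in $(\HH^2)^m$, comparison with curvature $-1$ lets one enlarge a large ball by a bounded amount while keeping polynomially many centers inside. Volume grows at rate $\sqrt m$, so this gains only a factor $e^{O(\sqrt n)}$.

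This leaves the question of whether the density is exponentially small in the dimension for all symmetric spaces of nonpositive curvature and all radii. We show that it is.

\subsection{Main results and general strategy}
Our main theorem is the following.

\begin{theorem}\label{main}
Let $X$ be a simply connected symmetric space of nonpositive curvature and dimension $n\geq 2$. For every $r>0$ and every integer $k\geq 2$,
\begin{equation}\label{kbound}
\delta(X,r)\leq k\exp\left(-\Bigl(1-\frac1k\Bigr)^2\frac{n}{16}\right).
\end{equation}
In particular, $\delta(X,r)\leq ne^{-n/16}$.
\end{theorem}

It follows from a local statement that applies to every packing, invariant or not.

\begin{theorem}\label{local}
For $X$, $r$ and $k$ as above, there is a bounded open set $W\subset X$ that contains at most $k$ points of any $r$-packing and satisfies
\[
\vol(W)\geq\exp\left(\Bigl(1-\frac1k\Bigr)^2\frac{n}{16}\right)\vol(B_r).
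\]
\end{theorem}

For locally symmetric spaces, we obtain an exponential improvement of the trivial volume bound.

\begin{corollary}\label{quotient}
Let $M$ be a complete manifold of finite volume with universal cover $X$ as above. If $M$ contains $N$ disjoint embedded balls of radius $r$, then
$\vol(M)\geq n^{-1}e^{n/16}N\vol(B_r)$.
\end{corollary}

In base $2$ our exponent is $0.0901\ldots$, so Theorem~\ref{main} does not improve the known bounds for $\R^n$ or $\HH^n$. Its content is the uniformity over all spaces and radii. We do not know whether the exponent $0.599$ of~\eqref{CZbound} is valid in this generality. An exponent linear in $n$ is the best one can have; see Proposition~\ref{lower}.

We now describe the proof. Counting centers in an enlarged region goes back to Blichfeldt~\cite{Bl}, as does the use of the sum of the squared distances between them. Sardari and Zargar~\cite{SZ} showed, for Euclidean packings and spherical codes, that the region can be enlarged past the point where a pointwise angle condition holds, provided the required inequality survives averaging. Our region $W$ is also controlled only through an average, taken here over the pairs in a configuration.

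The set $W$ is not a ball in general. In $(\HH^2)^m$, if $a_1,\dots,a_m$ are the distances to the base point in the factors, then
\[
W=\Bigl\{\sum_{i=1}^m\bigl(a_i^2-\kappa\,a_i\tanh a_i\bigr)<r^2\Bigr\},
\qquad \kappa:=\frac14\Bigl(1-\frac1k\Bigr)^2 .
\]
For large $r$ and $k$, this set reaches about $1/8$ beyond $B_r$ along a single factor. It reaches about $\sqrt m/8$ beyond $B_r$ along the diagonal, which is where the volume lies.

To count centers in $W$, we embed each noncompact irreducible factor of $X$ in a space of positive definite matrices. Given $k+1$ points, we join each pair by a path through an auxiliary matrix that depends on the pair and on all the remaining points. An individual path need not be short. However, the first-order cross terms cancel exactly in the average over pairs, and the second-order terms are small enough to leave a gain.

To estimate the volume of $W$, we push $B_r$ into $W$ along the gradient flow of a log-determinant. We prove that the Laplacian of this function is at least $n/2$ everywhere. The proof uses the antisymmetry of the Lie bracket and needs no classification.

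\subsection{Structure of the paper}
Section~\ref{matrices} contains the inequality for positive definite matrices. Section~\ref{test} introduces the log-determinant and studies its gradient flow. In Section~\ref{bounds}, we combine the two to prove the main results, and we give a lower bound. Section~\ref{numerics} lists numerical values for some spaces of higher rank.

\section{Mean distances between matrices}\label{matrices}
This section proves Proposition~\ref{mean}, which takes the place of the law of cosines. All matrices are real of a fixed size $m$, and $1$ also denotes the identity matrix. Functions of symmetric matrices are defined by the spectral theorem, and $\preceq$ is the positive semidefinite order. For positive definite $A$ and $P$, let
\[
D(A,P):=\frac12\Bigl(\sum_{i=1}^m\log^2\lambda_i(A^{-1}P)\Bigr)^{1/2},
\]
where the $\lambda_i$ are the eigenvalues. This is a metric, invariant under $A\mapsto gAg^{t}$ for invertible $g$; see~\cite[Chapter 6]{Bh}. For symmetric $x$ we have $D(e^{2x},1)^2=\tr x^2$.

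For symmetric $u$, put
\[
P(u):=\sqrt{1+u^2}+u .
\]
This matrix is positive definite, with inverse $\sqrt{1+u^2}-u$. The first lemma bounds the distance to $P(u)$ by a quadratic function of $u$. It rests on an integral representation of $D^2$ by log-determinants, a form of which appears in Weber and Sra~\cite[Appendix A]{WS}.

\begin{lemma}\label{tangent}
For all symmetric $x$ and $u$,
\[
D\bigl(e^{2x},P(u)\bigr)^2\leq\tr x^2-\tr(xu)+\frac12\tr\bigl(u^2\log(2\cosh x)\bigr).
\]
\end{lemma}

\begin{proof}
For $t>0$,
\[
\log^2t=2\int_0^1\log\frac{(1+st)(1+s/t)}{(1+s)^2}\,\frac{ds}{s}.
\]
Indeed, both sides vanish at $t=1$, and applying $t\,\frac{d}{dt}$ to either side gives $2\log t$. Let $A=e^{2x}$ and $P=P(u)$. Summing over the eigenvalues of $A^{-1}P$ gives
\begin{equation}\label{integral}
4D(A,P)^2=2\int_0^1\Bigl(\log\det(1+sA^{-1}P)+\log\det(1+sAP^{-1})-2m\log(1+s)\Bigr)\frac{ds}{s}.
\end{equation}
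The function $\log\det$ is concave on positive definite matrices. Its tangent planes at $A+s$ and at $A^{-1}+s$ yield
\begin{align*}
\log\det(1+sA^{-1}P)&\leq\log\det(1+sA^{-1})+s\tr\bigl((A+s)^{-1}(P-1)\bigr),\\
\log\det(1+sAP^{-1})&\leq\log\det(1+sA)+s\tr\bigl((A^{-1}+s)^{-1}(P^{-1}-1)\bigr).
\end{align*}
With $L:=\log(2\cosh x)$, we have
\[
\int_0^1(A+s)^{-1}ds=\log(1+e^{-2x})=L-x,\qquad
\int_0^1(A^{-1}+s)^{-1}ds=L+x.
\]
Substitute the two inequalities in~\eqref{integral}. The terms without $P$ give $4D(A,1)^2=4\tr x^2$, and so
\[
4D(A,P)^2\leq4\tr x^2-2\tr\bigl(x(P-P^{-1})\bigr)+2\tr\bigl(L(P+P^{-1}-2)\bigr).
\]
Finally, $P-P^{-1}=2u$ and $P+P^{-1}-2=2(\sqrt{1+u^2}-1)\preceq u^2$, while $L\succeq0$.
\end{proof}

We also need a scalar estimate.

\begin{lemma}\label{scalar}
For $\xi\in\R$ and $t=\tanh\xi$,
\[
(1+t^2)\log\cosh\xi+2t^2\log2\leq2\xi t .
\]
\end{lemma}

\begin{proof}
We have $\log\cosh\xi=\sum_{j\geq1}\frac{t^{2j}}{2j}$ and $\xi t=\sum_{j\geq1}\frac{t^{2j}}{2j-1}$. Hence
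\[
2\xi t-(1+t^2)\log\cosh\xi=\frac32t^2-\sum_{j\geq2}b_jt^{2j},
\qquad b_j:=\frac1{2j-2}-\frac2{2j-1}+\frac1{2j}>0 .
\]
Moreover,
\[
\sum_{j\geq2}b_j=\Bigl(\frac12-\frac13+\frac14-\cdots\Bigr)-\Bigl(\frac13-\frac14+\frac15-\cdots\Bigr)=\frac32-2\log2 .
\]
Since $t^{2j}\leq t^2$, the lemma follows.
\end{proof}

From now on, $k\geq2$ is an integer and $\kappa=\frac14(1-\frac1k)^2$. We write $\avg_i$ for the mean over $i\in\{0,\dots,k\}$, and $\avg_{i\neq j}$ for the mean over ordered pairs of distinct indices.

\begin{proposition}\label{mean}
For all symmetric matrices $x_0,\dots,x_k$,
\[
\avg_{i\neq j}D(e^{2x_i},e^{2x_j})^2\leq4\avg_i\bigl(\tr x_i^2-\kappa\tr(x_i\tanh x_i)\bigr).
\]
\end{proposition}

\begin{proof}
Put $A_i=e^{2x_i}$, $T_i=\tanh x_i$ and $L_i=\log(2\cosh x_i)$. Let $\theta=k/(k-1)$ and $\lambda=1/(2\theta^2)$. For $i\neq j$, define
\[
u_{ij}:=\lambda\Bigl(T_i+T_j-\frac1{k-1}\sum_{l\neq i,j}T_l\Bigr),\qquad P_{ij}:=P(u_{ij}).
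\]
Since $P_{ij}=P_{ji}$, the triangle inequality gives
$D(A_i,A_j)^2\leq2D(A_i,P_{ij})^2+2D(A_j,P_{ji})^2$. Thus
\begin{equation}\label{triangle}
\avg_{i\neq j}D(A_i,A_j)^2\leq4\avg_{i\neq j}D(A_i,P_{ij})^2 .
\end{equation}

Fix $i$, and set $M_i=\frac1k\sum_{j\neq i}T_j$ and $V_i=\frac1k\sum_{j\neq i}T_j^2$. Then $u_{ij}=\lambda T_i+\lambda\theta(T_j-M_i)$. The second summand has mean zero over $j\neq i$, so
\[
\frac1k\sum_{j\neq i}u_{ij}=\lambda T_i,\qquad
\frac1k\sum_{j\neq i}u_{ij}^2=\lambda^2T_i^2+\lambda^2\theta^2(V_i-M_i^2)\preceq\lambda^2\theta^2(T_i^2+V_i).
\]
Since $V_i\preceq1$ and $\log\cosh x_i\succeq0$, we also have
\[
\tr(L_iV_i)\leq\tr\log\cosh x_i+(\log2)\tr V_i .
\]
Lemma~\ref{tangent} now gives
\[
\frac1k\sum_{j\neq i}D(A_i,P_{ij})^2\leq\tr x_i^2-\lambda\tr(x_iT_i)
+\frac{\lambda^2\theta^2}{2}\Bigl(\tr(L_iT_i^2)+\tr\log\cosh x_i+(\log2)\tr V_i\Bigr).
\]

We average this over $i$. As $\avg_i\tr V_i=\avg_i\tr T_i^2$, the mean of the last bracket is
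\[
\avg_i\tr\bigl((1+T_i^2)\log\cosh x_i+2(\log2)T_i^2\bigr).
\]
By Lemma~\ref{scalar}, applied to the eigenvalues of $x_i$, this is at most $2\avg_i\tr(x_iT_i)$. Therefore
\[
\avg_{i\neq j}D(A_i,P_{ij})^2\leq\avg_i\bigl(\tr x_i^2-(\lambda-\lambda^2\theta^2)\tr(x_iT_i)\bigr).
\]
Since $\lambda-\lambda^2\theta^2=1/(4\theta^2)=\kappa$, the proposition follows from~\eqref{triangle}.
\end{proof}

\section{A subharmonic test function}\label{test}
In this section, $X$ is of noncompact type and carries the metric given by the Killing form. We construct a flow that expands volume at a rate proportional to $n$, and whose outward speed is the gain term of Proposition~\ref{mean}. For the standard facts on symmetric spaces, see~\cite{He}.

\subsection{Definition and derivatives}
Let $\fg=\fk\oplus\fp$ be the Cartan decomposition at $o$, with Cartan involution $\sigma$ and Killing form $B$. We give $\fg$ the inner product $\langle U,V\rangle=-B(U,\sigma V)$. Its restriction to $\fp=T_oX$ is the Riemannian metric, and $\dim\fp=n$. Traces are taken on $\fg$ unless stated otherwise.

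For $V\in\fp$, the operator $v=\ad V$ is symmetric and interchanges $\fk$ and $\fp$. Hence
\begin{equation}\label{traces}
\tr v=0,\qquad\tr v^2=|V|^2,\qquad\tr(v^2|_{\fp})=\tfrac12|V|^2 .
\end{equation}
Every point of $X$ is uniquely of the form $p=\exp(Y)o$ with $Y\in\fp$, and $d(o,p)=|Y|$.

Define $A(go):=\Ad(g)\Ad(g)^t$, a positive definite operator on $\fg$. Then $A(\exp(Y)o)=e^{2\ad Y}$, and
\begin{equation}\label{isometry}
d(p,q)=D\bigl(A(p),A(q)\bigr),
\end{equation}
because both sides are $G$-invariant and they agree when $p=o$. For $p=\exp(Y)o$ and $y=\ad Y$, put
\[
\Phi(p):=\log\det\frac{1+A(p)}{2}=\tr\log\cosh y,\qquad E(p):=\tr(y\tanh y).
\]
The smooth function $\Phi$ is the S-divergence~\cite{Sra} between $1$ and $A(p)$. Note that $0\leq E(p)\leq d(o,p)^2$.

\begin{lemma}\label{derivatives}
Let $Y,V\in\fp$, and put $T=\tanh(\ad Y)$ and $v=\ad V$. Along the geodesic $\gamma(t)=\exp(Y)\exp(tV)o$,
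\[
(\Phi\circ\gamma)'(0)=\tr(Tv),\qquad(\Phi\circ\gamma)''(0)=|V|^2-\tr(TvTv).
\]
\end{lemma}

\begin{proof}
With $y=\ad Y$, we have $A(\gamma(t))=e^ye^{2tv}e^y$. Up to an additive constant, $\Phi(\gamma(t))$ is therefore $\log\det M(t)$, where $M(t)=e^{-2y}+e^{2tv}$. Now $M(0)^{-1}=(1+T)/2$, $M'(0)=2v$ and $M''(0)=4v^2$. The first derivative is $\tr((1+T)v)=\tr(Tv)$. The second is
\[
2\tr\bigl((1+T)v^2\bigr)-\tr\bigl((1+T)v(1+T)v\bigr)=\tr v^2-\tr(TvTv).\qedhere
\]
\end{proof}

\subsection{The Laplacian}
We use the sign convention $\Delta=\operatorname{div}\nabla$.

\begin{proposition}\label{laplacian}
We have $\Delta\Phi\geq n/2$ at every point of $X$.
\end{proposition}

\begin{proof}
Let $T=\tanh(\ad Y)$. This operator is symmetric with norm at most $1$. It interchanges $\fk$ and $\fp$ because $\tanh$ is odd. Choose an orthonormal basis $e_1,\dots,e_n$ of $\fp$, and put $v_i=\ad e_i$. By Lemma~\ref{derivatives},
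\[
\Delta\Phi(\exp(Y)o)=n-\sum_i\tr(Tv_iTv_i).
\]
We must show that the sum is at most $n/2$.

Let $S,R_i\colon\fp\to\fk$ be the restrictions of $T$ and $v_i$. Then $Tv_i$ acts as $S^tR_i$ on $\fp$ and as $SR_i^t$ on $\fk$. The squares of these two blocks have equal traces. The matrix of $S^tR_i$ has $(j,l)$ entry
\[
\tau_{ijl}:=\bigl\langle e_j,T[e_i,e_l]\bigr\rangle .
\]
Consequently,
\begin{equation}\label{tau}
\sum_i\tr(Tv_iTv_i)=2\sum_{i,j,l}\tau_{ijl}\tau_{ilj}.
\end{equation}
The array $\tau$ is antisymmetric in its first and third indices, so $\tau_{jli}=-\tau_{ilj}$. Expanding a square gives
\[
0\leq\sum_{i,j,l}(\tau_{ijl}+\tau_{jli}+\tau_{lij})^2
=3\sum_{i,j,l}\tau_{ijl}^2-6\sum_{i,j,l}\tau_{ijl}\tau_{ilj}.
\]
Hence~\eqref{tau} is at most
\[
\sum_{i,j,l}\tau_{ijl}^2=\sum_{i,l}\bigl|T[e_i,e_l]\bigr|^2\leq\sum_{i,l}\bigl|[e_i,e_l]\bigr|^2=\sum_i\tr(v_i^2|_{\fp})=\frac n2,
\]
where the last step uses~\eqref{traces}.
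\end{proof}

\begin{remark}
The constant is sharp. On $\HH^2$, if $a$ is the distance from $o$ in the metric of curvature $-1$, then $\Phi=2\log\cosh a$. The Laplacian for the Killing metric is $1+\cosh^{-2}a$, which tends to $1=n/2$ as $a\to\infty$.
\end{remark}

\subsection{The gradient flow}
By Lemma~\ref{derivatives} and the Cauchy--Schwarz inequality, $|\nabla\Phi|^2\leq\dim\fg$. So $\nabla\Phi$ generates a flow $\varphi_t$ by diffeomorphisms of $X$, defined for all $t$.

\begin{proposition}\label{flow}
For $t\geq0$, the Jacobian of $\varphi_t$ is everywhere at least $e^{nt/2}$, and
\[
d(o,\varphi_tp)^2-2tE(\varphi_tp)\leq d(o,p)^2\qquad\text{for all }p\in X.
\]
\end{proposition}

\begin{proof}
The Jacobian at $p$ is $\exp\int_0^t\Delta\Phi(\varphi_sp)\,ds$. Thus the first assertion follows from Proposition~\ref{laplacian}.

For the second, choose a maximal abelian subspace $\fa\subset\fp$ with $p\in\exp(\fa)o$. Let $\Sigma$ be the set of restricted roots, with multiplicities $m_\alpha$. For $Y\in\fa$, the operator $T=\tanh(\ad Y)$ is scalar on each weight space of $\fa$ in $\fg$. If $V\in\fp$ is orthogonal to $\fa$, then $V$ lies in the sum of the root spaces, so $\ad V$ maps each weight space into the sum of the others. Hence $\tr(T\ad V)=0$.

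By Lemma~\ref{derivatives}, it follows that $\nabla\Phi$ is tangent to the flat $\exp(\fa)o$. Identify this flat isometrically with $\fa$. The flow line through $p$ then satisfies $Y'=F(Y)$, where $F$ is the Euclidean gradient of
\[
\Phi(Y)=\sum_{\alpha\in\Sigma}m_\alpha\log\cosh\alpha(Y).
\]
In particular,
\begin{equation}\label{radial}
\frac{d}{dt}|Y|^2=2\sum_{\alpha\in\Sigma}m_\alpha\,\alpha(Y)\tanh\alpha(Y)=2E(Y).
\end{equation}

We claim that $E$ is nondecreasing along the flow line. The function $\Phi$ on $\fa$ is convex and invariant under each root reflection $s_\alpha$. Thus $F(s_\alpha Y)=s_\alpha F(Y)$, and
\[
0\leq\bigl\langle F(Y)-F(s_\alpha Y),\,Y-s_\alpha Y\bigr\rangle=\frac{4\,\alpha(F(Y))\,\alpha(Y)}{|\alpha|^2}.
\]
The derivative of $\psi(\xi)=\xi\tanh\xi$ has the sign of $\xi$. Therefore
\[
\frac{d}{dt}E(Y)=\sum_{\alpha\in\Sigma}m_\alpha\,\psi'(\alpha(Y))\,\alpha(F(Y))\geq0,
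\]
as claimed. Integrating~\eqref{radial} now gives $|Y(t)|^2-|Y(0)|^2\leq2tE(Y(t))$.
\end{proof}

\section{Density bounds}\label{bounds}
We prove the main results in Subsection~\ref{upper} and a lower bound in Subsection~\ref{order}.

\subsection{The upper bound}\label{upper}
Let $X$ be any simply connected symmetric space of nonpositive curvature. Write
\[
X=X_0\times X_1\times\cdots\times X_s,
\]
where $X_0$ is Euclidean and the other factors are irreducible of noncompact type. Let $n_\nu=\dim X_\nu$, let $o_\nu$ be the base point of $X_\nu$, and write $p^\nu$ for the components of $p\in X$. Let $d_\nu$ be the Euclidean distance for $\nu=0$, and the distance of the Killing metric for $\nu\geq1$. There are constants $c_\nu>0$ with
\[
d(p,q)^2=\sum_\nu c_\nu\,d_\nu(p^\nu,q^\nu)^2 .
\]
The volume on $X$ is a constant multiple of the product of the volumes of the $(X_\nu,d_\nu)$.

For $\nu\geq1$, let $E_\nu$ and $\varphi^\nu_t$ be the function and the flow of Section~\ref{test}. On $X_0$, with $o_0=0$, put $E_0(Y)=|Y|^2$ and $\varphi^0_t(Y)=e^tY$.

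\begin{lemma}\label{factors}
Each factor $X_\nu$ has the following properties.
\begin{enumerate}
\item For all $p_0,\dots,p_k\in X_\nu$,
\[
\avg_{i\neq j}d_\nu(p_i,p_j)^2\leq4\avg_i\bigl(d_\nu(o_\nu,p_i)^2-\kappa E_\nu(p_i)\bigr).
\]
\item For $t\geq0$ and $p\in X_\nu$, we have $d_\nu(o_\nu,\varphi^\nu_tp)^2-2tE_\nu(\varphi^\nu_tp)\leq d_\nu(o_\nu,p)^2$.
\item For $t\geq0$, the Jacobian of $\varphi^\nu_t$ is at least $e^{n_\nu t/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\nu\geq1$. Property (1) is Proposition~\ref{mean} with $x_i=\ad Y_i$, where $p_i=\exp(Y_i)o_\nu$, combined with~\eqref{traces} and~\eqref{isometry}. Properties (2) and (3) are Proposition~\ref{flow}.

For $\nu=0$, expanding the squares gives
\[
\avg_{i\neq j}|Y_i-Y_j|^2\leq\frac{2(k+1)}{k}\avg_i|Y_i|^2\leq3\avg_i|Y_i|^2 .
\]
This implies (1), since $\kappa\leq1/4$. Property (2) is the inequality $e^{2t}(1-2t)\leq1$, and the Jacobian in (3) is $e^{n_0t}$.
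\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Put $E(p)=\sum_\nu c_\nu E_\nu(p^\nu)$, and define
\[
W:=\bigl\{p\in X:\ d(o,p)^2-\kappa E(p)<r^2\bigr\}.
\]
This set is open. It is bounded because $E(p)\leq d(o,p)^2$.

Let $p_0,\dots,p_k\in W$. Multiply Lemma~\ref{factors}(1) by $c_\nu$ and sum over $\nu$ to get
\[
\avg_{i\neq j}d(p_i,p_j)^2\leq4\avg_i\bigl(d(o,p_i)^2-\kappa E(p_i)\bigr)<4r^2 .
\]
Two of the points are therefore at distance less than $2r$. Hence $W$ contains at most $k$ points of any $r$-packing.

Let $\varphi$ be the product of the diffeomorphisms $\varphi^\nu_{\kappa/2}$. Summing Lemma~\ref{factors}(2) with the same weights gives
\[
d(o,\varphi p)^2-\kappa E(\varphi p)\leq d(o,p)^2,
\]
so $\varphi(B_r)\subset W$. By Lemma~\ref{factors}(3), the Jacobian of $\varphi$ is at least $e^{\kappa n/4}$. Thus $\vol(W)\geq e^{\kappa n/4}\vol(B_r)$, and $\kappa n/4=(1-\frac1k)^2\frac{n}{16}$.
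\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply~\eqref{intensity} to the set $W$ of Theorem~\ref{local}. The left side is at most $k$, which gives~\eqref{kbound}.

For $n\geq9$, take $k=\lceil n/8\rceil$. Since $(1-\frac1k)^2\geq1-\frac2k$, the right side of~\eqref{kbound} is at most
\[
k\,e^{n/(8k)}e^{-n/16}\leq e\lceil n/8\rceil e^{-n/16}\leq ne^{-n/16}.
\]
For $2\leq n\leq8$, we have $ne^{-n/16}>1$ and there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{quotient}]
The isometry group of $X$ has finitely many components. After passing to a finite cover, which preserves the proportion of volume occupied by the balls, we may assume that $M=\Gamma\backslash X$ for a lattice $\Gamma\subset G$.

The centers of the balls lift to a $\Gamma$-invariant $r$-packing $\mathcal P$. Choose $\Gamma g$ according to the invariant probability measure on $\Gamma\backslash G$. Then $g^{-1}\mathcal P$ is an invariant random packing. The image of $go$ is uniformly distributed in $M$, so this packing has density $N\vol(B_r)/\vol(M)$. Now apply Theorem~\ref{main}.
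\end{proof}

\begin{remark}
A factor of compact type may be added to $X$. On such a factor, take $E_\nu=0$ and the trivial flow. Lemma~\ref{factors}(1) then holds by the triangle inequality, (2) is an equality, and the Jacobian is $1$. So~\eqref{kbound} holds for every simply connected symmetric space, with $n$ the dimension of its nonpositively curved factor. The compact dimensions cannot be counted, since $\delta(\R\times S^m,r)\to1$ as $r\to\infty$.
\end{remark}

\subsection{The order of the exponent}\label{order}
The usual greedy construction gives a bound in the other direction.

\begin{proposition}\label{lower}
If $X$ is of noncompact type with the Killing metric, then $\delta(X,r)\geq2^{-n}e^{-r^2/3}$. In particular, $\log\delta(X,r)=-\Theta(n)$ as $n\to\infty$, uniformly in $X$ and in $0<r\leq\sqrt n$.
\end{proposition}

\begin{proof}
In exponential coordinates, the volume density at $Y\in\fa$ is
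\[
J(Y)=\prod_{\alpha>0}\Bigl(\frac{\sinh\alpha(Y)}{\alpha(Y)}\Bigr)^{m_\alpha}.
\]
We have $1\leq\frac{\sinh\xi}{\xi}\leq e^{\xi^2/6}$ and $\sum_{\alpha>0}m_\alpha\alpha(Y)^2=|Y|^2/2$. Hence $1\leq J(Y)\leq e^{|Y|^2/12}$, and so $\vol(B_{2r})\leq2^ne^{r^2/3}\vol(B_r)$.

By Borel~\cite{Bor}, $X$ covers a compact manifold. Its fundamental group is residually finite, so some finite cover $M$ has injectivity radius greater than $r$. Take a maximal $2r$-separated subset of $M$. The balls of radius $r$ about its points are embedded and disjoint, and those of radius $2r$ cover $M$. As in the proof of Corollary~\ref{quotient}, we obtain an invariant random packing of density at least $\vol(B_r)/\vol(B_{2r})$. The last assertion follows by combining this with Theorem~\ref{main}.
\end{proof}

\section{Numerics}\label{numerics}
The right side of~\eqref{kbound} can be made smaller than $1$ for every $n\geq40$; below that dimension, Theorem~\ref{main} gives no information. Table~\ref{values} records the bound for several spaces of higher rank. Each entry is rounded upward and holds for every radius.

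\begin{table}[h]
\centering
\begin{tabular}{l|r|r|r|l}
\hline
$X$ & rank & $n$ & $k$ & bound on $\delta(X,r)$\\
\hline
$\mathrm{SL}_{10}(\R)/\mathrm{SO}(10)$ & 9 & 54 & 6 & $5.8\times10^{-1}$\\
symmetric space of split $E_8$ & 8 & 128 & 15 & $1.5\times10^{-2}$\\
$\mathrm{SL}_{20}(\R)/\mathrm{SO}(20)$ & 19 & 209 & 25 & $1.5\times10^{-4}$\\
Siegel upper half space of genus $20$ & 20 & 420 & 51 & $5.7\times10^{-10}$\\
$(\HH^2)^{500}$ & 500 & 1000 & 124 & $2.5\times10^{-25}$\\
\hline
\end{tabular}
\caption{Upper bounds from~\eqref{kbound}.}\label{values}
\end{table}

\end{document}
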